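\documentclass[12pt, a4paper]{amsart}
\usepackage{hyperref, fullpage, amsmath, amsfonts, amsthm, amssymb}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}

\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\mfq}{\mathfrak{q}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rd}{rd}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title{Counting elements of small height in\\ fields with bounded local degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
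Bombieri and Zannier asked whether fields with uniformly bounded local degrees, like the compositum of all number fields of degree at most $d$, have the Northcott property. We prove that this holds on the exponential scale: for every $T$, a subfield of degree $n$ contains only $\exp(o(n))$ elements of height less than $T$. In particular, only finitely many number fields have both bounded local degrees and bounded root discriminant. The main step is a finiteness theorem for representations of profinite groups that satisfy a law.
\end{abstract}

\maketitle

\section{Introduction}

\noindent
Let $h$ be the absolute logarithmic Weil height. For a field $K\subseteq\Qbar$ and $T>0$ put
$$
 K_T:=\{\alpha\in K^\times:h(\alpha)<T\}.
$$
Following Bombieri and Zannier \cite{BZ}, $K$ has the {\bf Northcott property (N)} if all the sets $K_T$ are finite. Two questions from their paper have shaped the subject. The first is whether the compositum $\Q^{(d)}$ of all number fields of degree at most $d$ has (N). The second, which contains the first, is whether (N) holds for every field with {\bf uniformly bounded local degrees}, i.e.~every field whose local degrees over $\Q_p$ have a bound independent of $p$.

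Both questions are open, the first one for every $d\geq3$. Bombieri and Zannier settled the abelian case, and they showed that a field $K$ with uniformly bounded local degrees has $K_T$ finite when $T$ is small enough. For arbitrary $T$, the known results concern special subfields or subrings, see \cite{Widmer, MTWY, Kala}. In the other direction, Fehm \cite[Prop.~1.3]{Fehm} showed that (N) can fail in a field in which infinitely many primes split totally, and Checcoli and Fehm \cite{CF} that it can fail when the local degree is finite at every prime.

In a number field $K$ of degree $n$, the set $K_T$ has at most $\exp(O_T(n))$ elements \cite{LM}, and for large $T$ this order of growth is attained in class field towers. A positive answer to Bombieri and Zannier would replace this by $O_T(1)$ when the local degrees are bounded. We do not reach that bound, and so do not settle their questions. Our main result excludes exponential growth, for every $T$ and with no assumption on Galois groups or ramification:

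\begin{Theorem}\label{thm:count}
For all $b,T,c>0$ there exists $n_0$ with the following property. If $K$ is a number field of degree $n\geq n_0$ whose local degrees are all at most $b$, then
$$
 |K_T|<\exp(cn).
$$
\end{Theorem}

By \cite[Prop.~1]{BZ}, this applies to the number fields contained in $\Q^{(d)}$, for every $d$. Read through the geometry of numbers, it gives a form of Hermite's theorem in which the degree is replaced by the local degrees, and the discriminant $D_K$ by the {\bf root discriminant} $\rd(K):=|D_K|^{1/[K:\Q]}$:

\begin{Corollary}\label{cor:hermite}
Let $K$ run over the number fields whose local degrees are all at most $b$.
\begin{enumerate}
\item For every $R$, only finitely many $K$ satisfy $\rd(K)\leq R$.
\item The regulator satisfies $\Reg(K)^{1/[K:\Q]}\rightarrow\infty$ as $[K:\Q]\rightarrow\infty$.
\end{enumerate}
\end{Corollary}

A failure of (1) would have answered the second question of Bombieri and Zannier negatively. Infinitely many totally split primes do not suffice for (1), by the towers of Hajir, Maire and Ramakrishna \cite{HMR}, and so they do not suffice for Theorem \ref{thm:count} either.

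For fields that are Galois over $\Q$, part (1) is known. There a bound on the root discriminant confines the ramification to finitely many primes, and one concludes with a theorem of Segal \cite{Segal}, see Castillo \cite{Castillo} and Kala \cite[Prop.~2.1]{Kala}. The general case does not reduce to this one by taking Galois closures: like (N), boundedness of the root discriminant can be lost in the process \cite[Theorem E]{JT}. Our last result says that the Galois subfields nevertheless decide the matter as soon as the Galois group satisfies a {\bf law}, i.e.~some nontrivial element of a free group vanishes identically on it. We write $\mathfrak{f}(\rho)$ for the Artin conductor.

\begin{Theorem}\label{thm:law}
Let $L/\Q$ be a Galois extension whose group satisfies a law. Suppose that for every $R$, only finitely many finite Galois extensions $K/\Q$ inside $L$ have $\rd(K)\leq R$. Then for every $R$, only finitely many number fields $K\subseteq L$ have $\rd(K)\leq R$, and only finitely many irreducible complex representations $\rho$ of $\Gal(L/\Q)$ have $\mathfrak{f}(\rho)\leq R^{\dim\rho}$.
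\end{Theorem}

The hypotheses hold if $\Gal(L/\Q)$ has finite exponent, by the above. They also hold if it is solvable of finite derived length, by a theorem of Leshin \cite{Leshin}.

All three results rest on a group theoretic finiteness criterion, proved in Section \ref{sec:criterion}. It depends on the classification of finite simple groups through a theorem of Jones \cite{Jones}. To apply it to heights, we show that exponentially many small elements force large primes to ramify at only a small proportion of their places. This uses a determinant in the spirit of Silverman's inequality \cite{Silverman}, which underlies Widmer's criterion \cite{Widmer}. Here the rows come from many different small elements, and the bounded local degrees are used to make the determinant nonzero.

\section{A finiteness criterion}\label{sec:criterion}

\noindent
Let $G$ be a profinite group with its Haar probability measure. Representations are continuous, complex, finite dimensional and unitary, and are counted up to isomorphism. For a representation $\rho$ and $g\in G$ let
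$$
 \ell_\rho(g):=\frac{\rank(\rho(g)-1)}{\dim\rho}.
$$
This function is invariant under conjugation and inversion, and $\ell_\rho(gg')\leq\ell_\rho(g)+\ell_\rho(g')$. Hence
\begin{equation}\label{eq:comm}
 \ell_\rho([g,g'])\leq2\min\{\ell_\rho(g),\ell_\rho(g')\}.
\end{equation}
We call a set $\cR$ of irreducible representations of $G$ {\bf admissible} if for every $\epsilon>0$, the closed subgroup generated by
$$
 \Delta_\epsilon(\cR):=\{g\in G:\ell_\rho(g)\leq\epsilon\mbox{ for all }\rho\in\cR\}
$$
is open in $G$.

\begin{Theorem}\label{thm:criterion}
If $G$ satisfies a law, then every admissible set is finite.
\end{Theorem}

We need two lemmas. The first one passes small rank on to irreducible constituents.

\begin{Lemma}\label{lem:constituents}
Let $g\in G$ and let $\sigma$ be an irreducible representation of $G$.
\begin{enumerate}
\item If $\sigma$ occurs in $\C[X]$ for a finite transitive $G$-set $X$, then $\ell_\sigma(g)$ is at most the proportion of points of $X$ moved by $g$.
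\item If $\sigma$ occurs in $\End(\rho)$ for an irreducible $\rho$, then $\ell_\sigma(g)\leq2\ell_\rho(g)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For a representation $\pi$ and $u\in G$, let $P_{\pi,u}$ be the orthogonal projection whose kernel is the fixed space of $\pi(ugu^{-1})$. If $\pi$ is irreducible, Schur's lemma shows that $\int P_{\pi,u}\,du$ is the scalar $\ell_\pi(g)$. In particular, for every vector $v$ of $\sigma$,
\begin{equation}\label{eq:schur}
 \int\|P_{\sigma,u}v\|^2\,du=\ell_\sigma(g)\|v\|^2.
\end{equation}

(1) Fix $x\in X$. By Frobenius reciprocity we can take $v\neq0$ fixed by the stabilizer of $x$. The integrand in (\ref{eq:schur}) is at most $\|v\|^2$, and it vanishes when $g$ fixes $u^{-1}x$.

(2) Embed $\sigma$ in $\End(\rho)$, which carries the Hilbert--Schmidt norm. Take $v\neq0$ in $\sigma$ and write $P=P_{\rho,u}$. As $(1-P)v(1-P)$ is fixed by $ugu^{-1}$,
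$$
 \|P_{\sigma,u}v\|^2\leq\|v-(1-P)v(1-P)\|^2\leq\|Pv\|^2+\|vP\|^2.
$$
The right hand side has integral $2\ell_\rho(g)\|v\|^2$.
\end{proof}

The second lemma turns an element of small rank into a subgroup that acts on only a few blocks of a system of imprimitivity. Taking repeated commutators for such a purpose is a classical device from the theory of permutations of small support.

\begin{Lemma}\label{lem:blocks}
Let $\Gamma\subseteq{\rm U}(V)$ be a finite irreducible group whose nonabelian composition factors have order at most $B$, where $B\geq2$. Suppose that $\ell_V(g)\leq\epsilon$ for some $1\neq g\in\Gamma$. Then there exist an orthogonal decomposition $V=\bigoplus_{x\in X}V_x$ whose summands are permuted transitively by $\Gamma$, a subset $\Sigma\subseteq X$ with $0<|\Sigma|\leq4B\epsilon|X|$, and a subgroup $S\leq\Gamma$ that preserves each $V_x$ and has fixed space $V^S=\bigoplus_{x\notin\Sigma}V_x$.
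\end{Lemma}

\begin{proof}
It suffices to find $1\neq S\trianglelefteq M\trianglelefteq\Gamma$ with $\codim V^S\leq4B\epsilon\dim V$. Indeed, the isotypic components $V_x$ of $V$ under $M$ are permuted transitively by Clifford's theorem. Since $S$ is normal in $M$, on each of them it acts either trivially or without nonzero fixed vectors.

Let $F$ be the Fitting subgroup of $\Gamma$, and let $E$ be the product of its components, i.e.~of its subnormal quasisimple subgroups. Distinct components commute, $Z(E)\subseteq F$, and the centralizer of $FE$ in $\Gamma$ lies in $F$, see \cite[\S31]{Aschbacher}. Write $\ell=\ell_V$.

Suppose first that some $1\neq b\in F$ has $\ell(b)\leq4\epsilon$. Its normal closure $H$ in $\Gamma$ is nilpotent. Let $M$ be the last nontrivial term of the lower central series of $H$, which is an abelian normal subgroup of $\Gamma$. If $M=H$, put $a=b$. Otherwise, some element $u$ of the preceding term fails to commute with some $\Gamma$-conjugate $b'$ of $b$, and we put $a=[u,b']$. In both cases $1\neq a\in M$ and $\ell(a)\leq8\epsilon$ by (\ref{eq:comm}), so we can take $S=\langle a\rangle$.

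Now suppose that there is no such $b$. Then $g\notin F$, and $g$ centralizes $F$ by (\ref{eq:comm}). Therefore $g_1=[g,u]\neq1$ for some $u\in E$. We have $g_1\in E$ and $\ell(g_1)\leq2\epsilon$, so $g_1\notin Z(E)$. Hence $a=[g_1,u']\neq1$ for some element $u'$ of some component $S$. Again $a\in S$ and $\ell(a)\leq4\epsilon$, so $a$ does not lie in $Z(S)\subseteq F$. Thus $S$ is generated by the $S$-conjugates of $a$, of which there are at most $|S/Z(S)|\leq B$. This gives $\codim V^S\leq4B\epsilon\dim V$, and we take $M=E$.
\end{proof}

For a word $w$ in variables $t_1,\dots,t_k$ and a representation $\pi$, the operator
$$
 A_w:=\int_{G^k}\pi(w(g_1,\dots,g_k))\,dg_1\cdots dg_k
$$
has norm at most $1$ and commutes with $G$. If $\pi$ is irreducible, it is a scalar $\lambda_w(\pi)$.

\begin{Proposition}\label{prop:decay}
Suppose that the nonabelian composition factors of the finite continuous quotients of $G$ have order at most $B$, where $B\geq2$. Let $w\neq1$ be an element of a free group, let $\cR$ be admissible and let $\delta>0$. Then $|\lambda_w(\rho)|\leq\delta$ for all but finitely many $\rho\in\cR$.
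\end{Proposition}

The proof follows a block along the subwords of $w$ and perturbs one letter. This idea is taken from Ab\'ert's proof \cite{Abert} that groups with a separating action satisfy no law.

\begin{proof}
We use induction on the length $l$ of $w$, for all $\cR$ and $\delta$ at once. Conjugating $w$, renaming variables and inverting a variable do not change $\lambda_w$. So we may assume that $w=y_l\cdots y_1$ is cyclically reduced, with letters $y_i\in\{t_1^{\pm1},\dots,t_k^{\pm1}\}$ and $y_1=t_1$. For $1\leq i<l$ let $w_i=y_i\cdots y_1$. (For $l=1$ there are no such words, and the argument below gives the start of the induction.)

Let $\cR'$ be the set of irreducible constituents of the $\End(\rho)$ with $\rho\in\cR$. It is admissible by Lemma \ref{lem:constituents}(2). By induction, only finitely many $\sigma\in\cR'$ have $|\lambda_{w_i}(\sigma)|>\delta/(2l)$ for some $i<l$. Choose an open normal subgroup $U$ of $G$ on which all of these are trivial, and put
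$$
 \epsilon:=\frac{\delta}{8Bl\,[G:U]}.
$$
As $\cR$ is admissible, all but finitely many $\rho\in\cR$ are nontrivial on $\Delta_\epsilon(\cR)$. Fix such a $\rho$, acting on $V$. Let $X,\Sigma,S$ be given by Lemma \ref{lem:blocks} for $\Gamma=\rho(G)$, and put $s=|\Sigma|/|X|\leq4B\epsilon$.

Let $x\in\Sigma$ and $0\neq v\in V_x$. Suppose that $\mathbf{g}=(g_1,\dots,g_k)\in\Gamma^k$ satisfies $w_i(\mathbf{g})x\notin\Sigma$ for $1\leq i<l$. Then
$$
 w(g_1u,g_2,\dots,g_k)v=w(\mathbf{g})uv\quad\mbox{for all }u\in S.
$$
Indeed, a letter $y_i=t_1$ with $i>1$ applies $u$ to a vector in $V_{w_{i-1}(\mathbf{g})x}$. A letter $y_i=t_1^{-1}$ has $i<l$, since $w$ is cyclically reduced, and applies $u^{-1}$ to a vector in $V_{w_i(\mathbf{g})x}$. On all these spaces $S$ acts trivially. Moreover, the average of $uv$ over $u\in S$ is zero. Since $\lambda_w(\rho)v$ is the average of $w(g_1u,g_2,\dots,g_k)v$ over all $\mathbf{g}\in\Gamma^k$ and $u\in S$, we get
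$$
 |\lambda_w(\rho)|\leq\sum_{i=1}^{l-1}{\rm Prob}_{\mathbf{g}}\big(w_i(\mathbf{g})x\in\Sigma\big).
$$
Give $\C[X]$ the inner product of the uniform probability measure, and let $f$ be the characteristic function of $\Sigma$. Averaging over $x\in\Sigma$ gives
\begin{equation}\label{eq:return}
 |\lambda_w(\rho)|\leq\frac1s\sum_{i=1}^{l-1}\langle A_{w_i}f,f\rangle.
\end{equation}

Write $f=f_0+f_1$, where $f_0$ is the orthogonal projection of $f$ to $\C[X]^U$. Every $U$-orbit has at least $|X|/[G:U]$ elements. So $0\leq f_0\leq[G:U]s$ pointwise, and $\|f_0\|^2=\langle f_0,f\rangle\leq[G:U]s^2$. Sending $x$ to the orthogonal projection onto $V_x$ embeds $\C[X]$ in $\End(\rho)$, so the constituents of $\C[X]$ lie in $\cR'$. By the choice of $U$, each $A_{w_i}$ therefore has norm at most $\delta/(2l)$ on the orthogonal complement of $\C[X]^U$. As $\|f_1\|^2\leq s$, (\ref{eq:return}) yields
$$
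 |\lambda_w(\rho)|\leq l\left([G:U]s+\frac{\delta}{2l}\right)\leq\delta,
$$
which completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Let $w$ be a law of $G$. By Jones \cite{Jones} and the classification, only finitely many nonabelian finite simple groups satisfy $w$. So Proposition \ref{prop:decay} applies, while $\lambda_w(\rho)=1$ for every $\rho$.
\end{proof}

We now state the special case needed for Theorem \ref{thm:count}. For a number field $K$, let $X_K$ be the set of embeddings $K\rightarrow\Qbar$. For a prime number $p$, let $r_p(K)$ be the proportion of elements of $X_K$ that are not fixed by a given inertia group above $p$. Equivalently,
$$
 r_p(K)=\frac{1}{[K:\Q]}\sum_{v|p,\;v\text{ ramified}}[K_v:\Q_p].
$$
Let $L_m$ be the largest Galois extension of $\Q$ whose group has exponent dividing $m$.

\begin{Corollary}\label{cor:ram}
Let $m\geq1$, and let $(\delta_p)_p$ be real numbers with $\delta_p\rightarrow0$ as $p\rightarrow\infty$. Then only finitely many number fields $K\subseteq L_m$ satisfy $r_p(K)\leq\delta_p$ for all $p$.
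\end{Corollary}

\begin{proof}
Let $G=\Gal(L_m/\Q)$, and let $\cR$ consist of the irreducible constituents of $\C[X_K]$ for all such $K$. Given $\epsilon>0$, choose $p_0$ with $\delta_p\leq\epsilon$ for $p>p_0$. By Lemma \ref{lem:constituents}(1), $\Delta_\epsilon(\cR)$ contains all inertia groups above the primes $p>p_0$. Let $H$ be the closed normal subgroup that they generate. Then $G/H$ is the group of an extension ramified at only finitely many primes, so by Hermite's theorem it has only finitely many open subgroups of each index. Segal \cite{Segal} proved that a profinite group with this property and of finite exponent is finite. Hence $\cR$ is admissible, and it is finite by Theorem \ref{thm:criterion}. The kernels of its members intersect in an open subgroup, whose fixed field contains all our fields $K$.
\end{proof}

\section{Proof of Theorem \ref{thm:count}}

\noindent
We may assume that $b$ is an integer, and we put $m=b!$. A number field $K$ with local degrees at most $b$ lies in $L_m$ (cf.~\cite{Checcoli}). Indeed, by the Chebotarev density theorem, every element of the group of its Galois closure is a Frobenius element at an unramified prime, and its cycle lengths on $X_K$ are then local degrees of $K$. In a finite Galois extension of $\Q$ inside $L_m$, all residue degrees divide $m$. So do the ramification indices of the primes greater than $m$, as their inertia groups are tame and hence cyclic.

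Let $\mathcal{K}$ be the set of number fields $K\subseteq L_m$ that are generated by an element of $K_T$ and satisfy $|K_T|\geq\exp(c[K:\Q]/2)$. The main point is the following.

\begin{Proposition}\label{prop:ram}
For every $\delta>0$ there exists $p_0$ such that $r_p(K)\leq\delta$ for all $K\in\mathcal{K}$ and all primes $p>p_0$.
\end{Proposition}

\begin{proof}
Choose a prime $q>m$ so large that
$$
 \eta:=\frac{m(2T+\log2)}{\log q}\leq\frac\delta6.
$$
Put $Q=q^m$, and choose $0<\kappa<1$ with $\kappa(1-\log\kappa)<c/(2Q)$. None of these constants depends on $K$. Fix a place $\mfq$ of $\Qbar$ above $q$, and write $z\mapsto\overline{z}$ for reduction at $\mfq$. It maps $L_m$ into $\F_Q\cup\{\infty\}$.

Let $K=\Q(\theta)\in\mathcal{K}$ with $\theta\in K_T$, and write $n=[K:\Q]$ and $X=X_K$. Suppose that $p>Q$ is a prime with $r_p(K)>\delta$. We have to bound $p$ independently of $K$. Let $N$ be the Galois closure of $K(\mu_{Q-1})$ over $\Q$, and let $G=\Gal(N/\Q)$. The inertia groups above $p$ in $G$ fix $\mu_{Q-1}$, so they are cyclic of order dividing $m$. The absolute values $|\cdot|_v$ of $N$ are normalized to extend the usual ones of $\Q$, and in the product formula $v$ has weight $[N_v:\Q_v]/[N:\Q]$.

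\medskip\noindent{\em Step 1: Small elements are rarely congruent.}
Let $z\neq z'$ be elements of $N\cap L_m$ of height less than $T$. We claim that
\begin{equation}\label{eq:rare}
 \big|\{\sigma\in G:\overline{\sigma z}=\overline{\sigma z'}\}\big|\leq\eta|G|.
\end{equation}
The quantity
$$
 \frac{|z-z'|_v}{\max\{1,|z|_v\}\max\{1,|z'|_v\}}
$$
is at most $2$ at the archimedean places and at most $1$ at the others. It is at most $q^{-1/m}$ at those $v|q$ where $z$ and $z'$ have the same reduction. The weighted sum of its logarithms is $-h(z)-h(z')>-2T$, and (\ref{eq:rare}) follows.

\medskip\noindent{\em Step 2: Shattered sets.}
For $\alpha\in K$ and $a\in\F_Q$ let $Z(\alpha,a)=\{x\in X:\overline{x\alpha}=a\}$. Call $I\subseteq X$ {\em $a$-shattered} if every subset of $I$ has the form $I\cap Z(\alpha,a)$ with $\alpha\in K_T$.

Let $Y\subseteq X$ with $|Y|>\eta n$. By (\ref{eq:rare}), an element $\alpha\in K_T$ is determined by the $Q$ sets $Y\cap Z(\alpha,a)$. So for some $a$ there are at least $\exp(cn/(2Q))$ different sets $Y\cap Z(\alpha,a)$. On the other hand,
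$$
 \sum_{i\leq\kappa n}\binom ni\leq\kappa^{-\kappa n}(1+\kappa)^n\leq\exp\big(\kappa(1-\log\kappa)n\big)<\exp\big(cn/(2Q)\big).
$$
The Sauer--Shelah lemma \cite{Sauer} says that a family of more than $\sum_{i\leq d}\binom ni$ subsets of an $n$-element set cuts out all subsets of some set with $d+1$ elements. Thus $Y$ contains an $a$-shattered set with more than $\kappa n$ elements. Removing such sets from $X$ one after the other, we obtain a partition
$$
 X=I_1\sqcup\dots\sqcup I_r\sqcup Y_0,\qquad r\leq1/\kappa,\qquad|Y_0|\leq\eta n,
$$
in which each $I_i$ is $a_i$-shattered for some $a_i\in\F_Q$.

\medskip\noindent{\em Step 3: A set that sees the inertia.}
Fix a place $v_0|p$ of $N$ and a generator $\tau$ of its inertia group. Then $\tau_\sigma:=\sigma\tau\sigma^{-1}$ generates the inertia group of $\sigma v_0$. Choose $x_0\in X$ and $\sigma\in G$ uniformly and independently, and put
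$$
 x=\sigma x_0,\qquad y=\sigma\tau x_0=\tau_\sigma x.
$$
The probability that $x\neq y$ is $r_p(K)>\delta$. If $x_0\neq\tau x_0$, then $x_0\theta\neq\tau x_0\theta$. So by (\ref{eq:rare}), the probability that $x\neq y$ and $\overline{x\theta}=\overline{y\theta}$ is at most $\eta$. Each of $x$ and $y$ lies in $Y_0$ with probability at most $\eta$. Hence with probability at least $\delta/2$ we have $x,y\notin Y_0$ and $\overline{x\theta}\neq\overline{y\theta}$. In that case at least one of these two reductions is finite, so $x$ and $y$ lie together in one of the at most $Q/\kappa^2$ sets
$$
 I=\big(I_i\cap Z(\theta,a)\big)\cup\big(I_j\setminus Z(\theta,a)\big),\qquad 1\leq i,j\leq r,\quad a\in\F_Q.
$$
We can therefore fix $i$, $j$ and $a$ such that the numbers $e_\sigma:=|\{x\in I:x\neq\tau_\sigma x\in I\}|$ satisfy
\begin{equation}\label{eq:edges}
 \frac1{|G|}\sum_{\sigma\in G}e_\sigma\geq\frac{\delta\kappa^2}{2Q}\,n.
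\end{equation}

\medskip\noindent{\em Step 4: A nonzero determinant.}
For $a'\in\F_Q$, let $\omega\in\mu_{Q-1}\cup\{0\}$ be the element with $\overline\omega=a'$, and define
$$
 \phi_{a'}(z):=\frac{1-u}{1-u+u^2},\qquad\mbox{where }u=(z-\omega)^{Q-1}.
$$
If $z\in L_m$, then $\overline u\in\{0,1,\infty\}$. So $\phi_{a'}(z)$ is defined, and it reduces to $1$ if $\overline z=a'$ and to $0$ otherwise. For each $J\subseteq I$ choose $\alpha_J,\beta_J\in K_T$ with
$$
 I_i\cap Z(\alpha_J,a_i)=I_i\cap J,\qquad I_j\cap Z(\beta_J,a_j)=I_j\cap J,
$$
and for $x\in X$ put
$$
 \gamma_{J,x}:=\phi_a(x\theta)\,\phi_{a_i}(x\alpha_J)+\big(1-\phi_a(x\theta)\big)\,\phi_{a_j}(x\beta_J)\in N.
$$
These numbers have three properties:
\begin{enumerate}
\item[(a)] For $x\in I$, $\gamma_{J,x}$ reduces to $1$ if $x\in J$ and to $0$ otherwise.
\item[(b)] $h(\gamma_{J,x})\leq T'$, where $T'$ depends only on $T$ and $Q$.
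\item[(c)] $\tau_\sigma\gamma_{J,x}=\gamma_{J,\tau_\sigma x}$ for all $\sigma\in G$, since $\tau_\sigma$ fixes $\mu_{Q-1}$.
\end{enumerate}
Let $k=|I|$ and consider the $2^k\times2^k$ determinant
$$
 D:=\det\Big(\prod_{x\in J'}\gamma_{J,x}\Big)_{J,J'\subseteq I}.
$$
By (a), the $(J,J')$ entry reduces to $1$ if $J'\subseteq J$ and to $0$ otherwise. The reduced matrix is thus unitriangular for a suitable ordering, and $D\neq0$.

\medskip\noindent{\em Step 5: The product formula.}
The row indexed by $J$ is the tensor product of the vectors $(1,\gamma_{J,x})$ for $x\in I$. Put
$$
 M_v:=\prod_{J\subseteq I}\prod_{x\in I}\max\{1,|\gamma_{J,x}|_v\}.
$$
Then $|D|_v\leq M_v$ at the finite places, and $|D|_v\leq2^{k2^{k-1}}M_v$ at the archimedean ones by Hadamard's inequality. At $v=\sigma v_0$ we claim that
\begin{equation}\label{eq:gain}
 |D|_v\leq p^{-2^ke_\sigma/(12m)}M_v.
\end{equation}

To see this, divide $(1,\gamma_{J,x})$ by $\gamma_{J,x}$ if $|\gamma_{J,x}|_v>1$, and leave it unchanged otherwise. This gives $v$-integral vectors $\xi_{J,x}$, and the matrix with rows $\bigotimes_{x\in I}\xi_{J,x}$ has determinant of absolute value $|D|_v/M_v$. By (c) we have $\xi_{J,\tau_\sigma x}=\tau_\sigma\xi_{J,x}$, which is congruent to $\xi_{J,x}$ modulo the maximal ideal of $v$.

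Each ordered pair $(x,\tau_\sigma x)$ meets at most two others. So $I$ contains at least $e_\sigma/3$ disjoint pairs $\{x,\tau_\sigma x\}$ with $x\neq\tau_\sigma x$. For each of them, the two mixed coordinates of $\xi_{J,x}\otimes\xi_{J,\tau_\sigma x}$ are congruent. Replace one of these coordinates by their difference, which has absolute value at most $p^{-1/m}$. Doing so for all the chosen pairs is a unimodular transformation of the columns that does not depend on $J$. Afterwards, the entries of a column are at most $p^{-\nu/m}$ in absolute value, where $\nu$ is the number of pairs at which this column uses the new coordinate. Each pair is counted in a quarter of the $2^k$ columns, which proves (\ref{eq:gain}).

Now the product formula for $D$, together with (b), (\ref{eq:edges}) and (\ref{eq:gain}), gives
$$
 0\leq k2^kT'+k2^{k-1}\log2-\frac{2^k}{12m}\cdot\frac{\delta\kappa^2}{2Q}\,n\log p.
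$$
As $k\leq n$, we conclude that $\log p\leq24mQ(T'+1)/(\delta\kappa^2)$, which does not depend on $K$.
\end{proof}

By Proposition \ref{prop:ram} and Corollary \ref{cor:ram}, the set $\mathcal{K}$ is finite. By Northcott's theorem there is then a constant $C$ with $|K'_T|\leq C$ for all $K'\in\mathcal{K}$.

Finally, let $K\subseteq L_m$ be any number field of degree $n$ with $|K_T|\geq\exp(cn)$. It has at most $n^{\log_2n}$ subfields, because every subgroup of $\Gal(\Qbar/\Q)$ containing $\Gal(\Qbar/K)$ is generated by the latter and at most $\log_2n$ of its cosets. So if $n$ is large in terms of $c$, at least $\exp(cn/2)$ elements of $K_T$ generate the same subfield $K'$. Then $K'\in\mathcal{K}$, hence $\exp(cn/2)\leq C$, and $n$ is bounded. This proves Theorem \ref{thm:count}.

\begin{Remark}
The bound $p_0$ grows very fast as $\delta\rightarrow0$, so it is essential that Corollary \ref{cor:ram} allows $\delta_p$ to decay arbitrarily slowly. The obstacle to proving (N) by this method is Step 2: a shattered set of size proportional to $n$ requires exponentially many small elements.
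\end{Remark}

\section{Proof of Corollary \ref{cor:hermite}}

\noindent
We use the counting form of Minkowski's theorem: a compact symmetric convex body of volume $V$ in $\mathbb{R}^r$ contains at least $V/(2^r\det\Lambda)$ points of a lattice $\Lambda$. Let $n=[K:\Q]$.

(1) Applied to $\mathcal{O}_K$, this gives at least $t^n|D_K|^{-1/2}$ algebraic integers in $K$ all of whose conjugates have absolute value at most $t$. If $\rd(K)\leq R$, take $t=3\sqrt R$ and $T=1+\log t$ to get $|K_T|\geq3^n-1\geq2^n$. So $n$ is bounded by Theorem \ref{thm:count}. Then $|D_K|$ is bounded as well, and Hermite's theorem leaves only finitely many $K$.

(2) Let $r$ be the unit rank, so that $n/2-1\leq r<n$. Map a unit $u$ to the vector of the numbers $[K_v:\mathbb{R}]\log|u|_v$, where $v$ runs over all archimedean places but one. The image is a lattice of determinant $\Reg(K)$ in $\mathbb{R}^r$, and a unit that is mapped into $[-t,t]^r$ has height at most $rt/n<t$. Hence $|K_t|\geq t^r/\Reg(K)$. For every $t>1$, Theorem \ref{thm:count} now gives $\liminf\Reg(K)^{1/n}\geq\sqrt t$ as $n\rightarrow\infty$.

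\section{Proof of Theorem \ref{thm:law}}

\noindent
Let $G=\Gal(L/\Q)$. Write $G_p^u$ for the ramification groups in the upper numbering at a place above $p$, so that $G_p^u$ is the inertia group for $-1<u\leq0$. For a representation $\pi$ of $G$ on $V$, the exponent of $p$ in $\mathfrak{f}(\pi)$ is
\begin{equation}\label{eq:conductor}
 \int_{-1}^\infty\codim V^{G_p^u}\,du,
\end{equation}
and $\mathfrak{f}(\C[X_K])=|D_K|$, see \cite[Ch.~VI, \S\S2--3]{Serre}.

For $j\geq2$, let $\Delta^{(j)}$ be the union of all conjugates of the groups $G_p^0$ with $p>j$ and $G_p^j$ with $p\leq j$. By (\ref{eq:conductor}), every finite Galois extension of $\Q$ fixed by $\Delta^{(j)}$ has root discriminant at most $(j!)^{j+1}$. By assumption there are only finitely many of these in $L$, so the closed subgroup generated by $\Delta^{(j)}$ is open.

Fix $R\geq1$. If $\mathfrak{f}(\pi)\leq R^{\dim\pi}$ and $g$ is conjugate to an element of $G_p^u$ with $u\geq0$, then (\ref{eq:conductor}) gives $(u+1)\,\ell_\pi(g)\log p\leq\log R$. Therefore
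$$
 \ell_\pi(g)\leq\frac{\log R}{\log j}\quad\mbox{for all }g\in\Delta^{(j)}.
$$
Hence the irreducible $\rho$ with $\mathfrak{f}(\rho)\leq R^{\dim\rho}$ form an admissible set, which is finite by Theorem \ref{thm:criterion}.

If $K\subseteq L$ has $\rd(K)\leq R$, the same bound holds for $\pi=\C[X_K]$. The proportion of points of $X_K$ moved by $g$ is at most $2\ell_\pi(g)$, since a cycle of length $d\geq2$ contributes $d-1$ to the rank of $\pi(g)-1$. By Lemma \ref{lem:constituents}(1), the irreducible constituents of all these $\C[X_K]$ again form an admissible set. It is finite by Theorem \ref{thm:criterion}, so all such $K$ lie in a single number field.

\begin{thebibliography}{MTWY26}

\bibitem[Ab\'e05]{Abert}
M.~Ab\'ert.
Group laws and free subgroups in topological groups.
{\em Bull. London Math. Soc.} 37:525--534, 2005.

\bibitem[Asc00]{Aschbacher}
M.~Aschbacher.
{\em Finite Group Theory}. Second edition, Cambridge University Press, 2000.

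\bibitem[BZ01]{BZ}
E.~Bombieri and U.~Zannier.
A note on heights in certain infinite extensions of $\Q$.
{\em Rend. Lincei Mat. Appl.} 12:5--14, 2001.

\bibitem[Cas26]{Castillo}
B.~Castillo.
The Northcott property for composites of number fields of bounded degree.
arXiv:2605.27232.

\bibitem[Che13]{Checcoli}
S.~Checcoli.
Fields of algebraic numbers with bounded local degrees and their properties.
{\em Trans. Amer. Math. Soc.} 365:2223--2240, 2013.

\bibitem[CF21]{CF}
S.~Checcoli and A.~Fehm.
On the Northcott property and local degrees.
{\em Proc. Amer. Math. Soc.} 149:2403--2414, 2021.

\bibitem[Feh18]{Fehm}
A.~Fehm.
Three counterexamples concerning the Northcott property of fields.
{\em Rend. Lincei Mat. Appl.} 29:309--314, 2018.

\bibitem[HMR21]{HMR}
F.~Hajir, C.~Maire and R.~Ramakrishna.
Cutting towers of number fields.
{\em Ann. Math. Qu\'ebec} 45:321--345, 2021.

\bibitem[JT26]{JT}
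P.~K.~Jha and R.~Thangadurai.
Heights in algebraic extensions of bounded root discriminant.
arXiv:2612.33963.

\bibitem[Jon74]{Jones}
G.~A.~Jones.
Varieties and simple groups.
{\em J. Austral. Math. Soc.} 17:163--173, 1974.

\bibitem[Kal26]{Kala}
S.~Kala.
On the Northcott property for infinite nonabelian extensions.
arXiv:2612.42887.

\bibitem[Les13]{Leshin}
J.~Leshin.
Solvable number field extensions of bounded root discriminant.
{\em Proc. Amer. Math. Soc.} 141:3341--3352, 2013.

\bibitem[LM04]{LM}
T.~Loher and D.~Masser.
Uniformly counting points of bounded height.
{\em Acta Arith.} 113:277--297, 2004.

\bibitem[MTWY26]{MTWY}
S.~H.~Man, N.~Technau, M.~Widmer and P.~Yatsyna.
Height lower bounds for elements of highly composite rings.
arXiv:2608.11904.

\bibitem[Sau72]{Sauer}
N.~Sauer.
On the density of families of sets.
{\em J. Combin. Theory Ser. A} 13:145--147, 1972.

\bibitem[Seg18]{Segal}
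D.~Segal.
Remarks on profinite groups having few open subgroups.
{\em J. Comb. Algebra} 2:87--101, 2018.

\bibitem[Ser79]{Serre}
J.-P.~Serre.
{\em Local Fields}. Springer, 1979.

\bibitem[Sil84]{Silverman}
J.~H.~Silverman.
Lower bounds for height functions.
{\em Duke Math. J.} 51:395--403, 1984.

\bibitem[Wid23]{Widmer}
M.~Widmer.
On the Northcott property for infinite extensions.
{\em Essential Number Theory} 2:1--14, 2023.

\end{thebibliography}

\end{document}
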